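# Fiber-preserving virtual domination of 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed oriented irreducible 3-manifold with positive simplicial volume, and let $N$ be any closed oriented surface bundle over the circle. We prove that some finite cover of $M$ fibers over the circle and has a fiber-preserving map of non-zero degree to $N$. This answers a question of Agol for closed hyperbolic 3-manifolds.

## 1. Introduction

Manifolds and surfaces are compact, connected and oriented, unless we say otherwise. A *fibration* of a closed 3-manifold is a bundle projection to $S^1=\mathbb R/\mathbb Z$ with connected fibers.

A closed 3-manifold $M$ *virtually dominates* $N$ if a finite cover of $M$ maps to $N$ with non-zero degree. Given fibrations $\pi_M$ and $\pi_N$, a map $f:M\to N$ is *fiber-preserving* if $\pi_N\circ f=\pi_M$. Such a map relates the two monodromies as well as the two manifolds.

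Agol [Ag13] proved that closed hyperbolic 3-manifolds virtually fiber, and Przytycki and Wise [PW] extended this to mixed 3-manifolds. Virtual domination was established by Sun and by Liu and Sun.

**Theorem 1.1** ([Su1, LS, Su2]). *A closed 3-manifold with positive simplicial volume has finite covers mapping with degree one onto any prescribed closed 3-manifold.*

A version for cusped manifolds is proved in [Su3]. Among the questions that close his ICM address [Ag14], Agol asked whether the two properties can be combined: do any two hyperbolic 3-manifolds have fibered finite covers related by a fiber-preserving map of non-zero degree?

Non-zero degree maps between surface bundles were studied by Boileau and Wang [BW], without prescribing the commensurability class of the domain. Theorem 1.1 and Agol's fibering criterion [Ag08] give a virtual domination under which a fibered class pulls back to the *closure* of a fibered cone. To our knowledge, nothing stronger was known in general. Our main result is the following.

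**Theorem 1.2.** *Let $M$ be a closed irreducible 3-manifold with positive simplicial volume, and let $\pi_N:N\to S^1$ be a fibration of a closed 3-manifold. Then there are a finite cover $M'$ of $M$, a fibration of $M'$, and a fiber-preserving map $f:M'\to N$ of non-zero degree.*

So Agol's question has a positive answer for closed manifolds. Moreover, the target need not be hyperbolic, it need not be replaced by a cover, and its fibration can be prescribed. Taking $N$ hyperbolic shows that both hypotheses on $M$ are necessary.

**Corollary 1.3.** *Let $M$ be as in Theorem 1.2.*

1. *Let $\psi$ be an orientation-preserving homeomorphism of a closed surface $\Sigma$. Then some finite cover of $M$ is the mapping torus of a homeomorphism $\psi':\Sigma'\to\Sigma'$ such that $p\circ\psi'\simeq\psi\circ p$ for a map $p:\Sigma'\to\Sigma$ of non-zero degree.*
2. *The eigenvalues of the homological monodromies of the fibrations of finite covers of $M$ are exactly the algebraic units.*

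Liu [Li] obtained an eigenvalue off the unit circle by lifting a given fibration. Part (2) prescribes the eigenvalue, but changes the fibration.

Our proof does not control the degree, and it does not treat manifolds with boundary.

**Question 1.4.** Can $f$ in Theorem 1.2 have degree one? Does the theorem hold for proper maps between cusped hyperbolic 3-manifolds?

We recall the method of [Su1, LS, Su2, Su3]. One takes a neighborhood of the 2-skeleton of $N$ and replaces its 2-handles by thickened surfaces of high genus. The good pants construction realizes the result as the convex core of a subgroup of $\pi_1(M)$, and separability embeds it in a finite cover. The core is pinched onto the 2-skeleton, and its complement is collapsed. The resulting map kills the quasi-Fuchsian surface groups on the boundary of the core. Hence no class pulled back by it is fibered, in this cover or in any further one.

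We use the same method, with two nested cores $Z\subset Y$.

- The inner core $Z$ is modeled on the complement of a section of $\pi_N$. It maps to $N$, with $\partial Z$ going to the section. If the class $\theta\in H^1(Z;\mathbb Z)$ pulled back from $\pi_N$ virtually extends to a fibered class, the complement of $Z$ can be mapped to the section by that class.
- The outer core $Y$ is the exterior of a graph lying in a fiber of a closed surface bundle. It is arranged so that no essential loop in $Z$ is homotopic into $\partial Y$.

A fiber contained in $Y$ gives a class $\phi$ extending $\theta$. Agol's criterion virtually perturbs $\phi$ to a fibered class, but changes it on $Z$. We undo this change by a class supported in the preimage of $Y$, and a Thurston norm computation shows that the corrected class is still fibered.

To pass from $Z$ to $Y$, we must attach a thickened surface along a curve over which we have no geometric control. Theorem 5.4 does this for an arbitrary convex cocompact subgroup.

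Sections 2 and 3 collect the results that we use. Section 4 reduces the domain and the target. Section 5 proves Theorem 1.2 and Corollary 1.3, assuming Theorem 5.4, which is proved in Section 6.

## 2. Preliminary on Kleinian groups

Let $M$ be as in Theorem 1.2. Let $\Gamma<\mathrm{PSL}_2(\mathbb C)$ be $\pi_1(M)$ if $M$ is hyperbolic, and the group of a hyperbolic JSJ piece otherwise. Finitely generated subgroups of $\Gamma$ are separable [Ag13, Wi].

For $K<\Gamma$, write $\Lambda(K)$ for the limit set and $\Omega(K)=S^2\setminus\Lambda(K)$. The group $K$ is *convex cocompact* if its Kleinian manifold $(\mathbb H^3\cup\Omega(K))/K$ is compact. We say that a 3-manifold $X$ with nonempty boundary is *realized* if it is homeomorphic to the Kleinian manifold of a convex cocompact subgroup of $\Gamma$. We then identify $\pi_1(X)$ with that subgroup.

A realized manifold $X$ is aspherical, and every finitely generated subgroup of $\pi_1(X)$ is convex cocompact (Thurston; see [Ca]). By uniqueness of compact cores [MMS], an irreducible $\pi_1$-injective 3-dimensional submanifold of a finite cover of $X$ is again realized.

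We use two consequences of the good pants construction. The first is the main construction of [LS] for cocompact $\Gamma$, and of [Su2, Sections 4 and 5] otherwise. It is outlined in [Su3, Section 1].

**Theorem 2.1.** *Let $N$ be a closed hyperbolic 3-manifold with a geometric triangulation. For each triangle $\Delta$ there is a surface $S_\Delta$ of positive genus with connected boundary, such that the following manifold $\mathcal Z$ is realized: take the handle neighborhood of $N^{(2)}$ and replace each 2-handle $\Delta\times I$ by $S_\Delta\times I$.*

**Theorem 2.2** ([KM, KW, CF]). *Every open round annulus in $S^2$ contains the limit circle of a convex cocompact closed surface subgroup of $\Gamma$, separating the two boundary circles of the annulus.*

We also need the following case of the Klein–Maskit combination theorem.

**Theorem 2.3** ([Ma, VII.C.2]). *Let $K_1,K_2<\Gamma$ be convex cocompact, with a common proper subgroup $C$ that is trivial or cyclic. Let $B_1,B_2$ be the closed discs bounded by a Jordan curve containing $\Lambda(C)$. Suppose that for $i=1,2$, the disc $B_i$ is $C$-invariant, $B_i\setminus\Lambda(C)\subset\Omega(K_i)$, and $gB_i\cap B_i=\emptyset$ for all $g\in K_i\setminus C$.*

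*Then $K=\langle K_1,K_2\rangle\cong K_1*_CK_2$ is convex cocompact, and $\Omega(K_i)\setminus K_iB_i\subset\Omega(K)$. Its Kleinian manifold is obtained by gluing those of $K_1$ and $K_2$ along the surfaces $(B_i\setminus\Lambda(C))/C$.*

## 3. Preliminary on retractions and the Thurston norm

### 3.1. Virtual retractions

**Theorem 3.1.** *After replacing $M$ by a finite cover, $\pi_1(M)$ is RFRS, and every convex cocompact subgroup of $\Gamma$ is a retract of a finite-index subgroup of $\pi_1(M)$.*

For hyperbolic $M$ this follows from [Ag08, Ag13, HW08]. For mixed $M$ it follows from [PW] and the proposition in [CG, Section 6]. The proof of that proposition uses only that the subgroup is geometrically finite and has no parabolics.

The next lemma is the trivial wall projection theorem of Haglund and Wise [HW12, Section 5], in algebraic form. We include the argument. It applies to the group of any realized manifold, since such a group is hyperbolic and virtually compact special [Wi].

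**Lemma 3.2.** *Let $G$ be a torsion-free, hyperbolic, virtually compact special group. Let $H,K<G$ be quasiconvex, with $H\cap gKg^{-1}=1$ for all $g\in G$. Then there are a finite-index subgroup $G_1<G$ and a homomorphism $\rho:G_1\to H$ that is the identity on $G_1\cap H$ and is trivial on every $G_1\cap gKg^{-1}$.*

*Proof.* Let $G$ act geometrically on a CAT(0) cube complex $\mathcal X$ with virtually special quotient. The groups $H$ and $K$ act cocompactly on convex subcomplexes $\mathcal A$ and $\mathcal B$ [Ha].

At most $D$ hyperplanes cross both $\mathcal A$ and $g\mathcal B$, for some $D$ independent of $g$. Otherwise, by hyperbolicity, $\mathcal A$ would fellow travel with translates of $\mathcal B$ for arbitrarily long, and $H$ would meet a conjugate of $K$ nontrivially. Call a pair of hyperplanes crossing $\mathcal A$ *remote* if $D$ other hyperplanes separate them. No translate of $\mathcal B$ crosses both members of a remote pair.

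Since $\mathcal X$ is finite dimensional, there is $r$ such that an edge path in $\mathcal A$ with endpoints at distance $r$ crosses a remote pair. Let $\mathcal P$ be the set of remote pairs that meet a common $r$-ball centered in $\mathcal A$. It consists of finitely many $H$-orbits, and every unbounded edge path in $\mathcal A$ crosses a pair in $\mathcal P$.

For a hyperplane $w$, the set $T_w=\{g: w\text{ crosses }g\mathcal B\}$ is a finite union of double cosets $\mathrm{Stab}(w)gK$. For $(w,w')\in\mathcal P$ we have $1\notin T_wT_{w'}^{-1}$. Finite products of quasiconvex subgroups of $G$ are separable [Mi]. So there is a finite-index normal subgroup $G_0$ that misses all these sets and has $\mathcal X/G_0$ special. No translate of $\mathcal B$ then crosses $G_0$-translates of both members of a pair in $\mathcal P$.

Apply canonical completion and retraction [HW08, Section 6] to $\mathcal A/(H\cap G_0)\to\mathcal X/G_0$. This gives a finite-index subgroup $G_1<G_0$ and a retraction $\rho:G_1\to H\cap G_0$. It also gives a $\rho$-equivariant map $\mathcal X\to\mathcal A$ that sends each edge to a path crossing only $G_0$-translates of the hyperplane dual to that edge.

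Let $k\in G_1\cap gKg^{-1}$. A $k$-invariant edge path in $g\mathcal B$ is sent to a $\rho(k)$-invariant path that crosses no pair in $\mathcal P$. The image is therefore bounded, and $\rho(k)=1$. ∎

### 3.2. The Thurston norm

For a closed 3-manifold, let $x$ be the Thurston norm on $H^1\cong H_2$. We use the following facts.

**(T1)** The norm $x$ is half the Gromov norm [Ga, Corollary 6.18]. Hence it does not increase under maps induced on $H_2$, and pulling a class back to a finite cover multiplies it by the degree.

**(T2)** Fibers minimize the norm, and an incompressible surface in the class of a fiber is isotopic to a fiber if it is connected. When the fibers have negative Euler characteristic, the fibered classes are the rational points of a disjoint union of open convex cones. Each such *fibered cone* is the interior of $\{x=e\}$, for a linear functional $e\le x$ [Th].

**(T3)** If the manifold is irreducible and has RFRS fundamental group, each non-zero integral class pulls back to the closure of a fibered cone in some finite cover [Ag08, Theorem 5.1].

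## 4. Reduction of the domain and target in Theorem 1.2

We may replace $M$ by a finite cover, so we assume from now on that the conclusion of Theorem 3.1 holds. The following standard argument lets us assume that $N$ is hyperbolic.

**Lemma 4.1.** *Every fibered closed 3-manifold $N$ is the target of a fiber-preserving map of non-zero degree from a fibered closed hyperbolic 3-manifold.*

*Proof.* Let $\psi:\Sigma\to\Sigma$ be the monodromy, chosen to fix a set $V$ of six points. The kernel of $\mathrm{Mod}(\Sigma,V)\to\mathrm{Mod}(\Sigma)$ is infinite and normal, so it contains independent pseudo-Anosov classes [Iv]. It thus acts non-elementarily on the curve graph, which is hyperbolic and whose loxodromic mapping classes are the pseudo-Anosov ones [MM].

Choose a loxodromic $\tau$ in the kernel such that $\psi$ does not send its attracting point to its repelling point. Then $\psi\tau^n$ is loxodromic for large $n$. So we may assume that $\psi$ is pseudo-Anosov relative to $V$.

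Give $\Sigma$ a cone point of order two at each point of $V$. A torsion-free characteristic subgroup of finite index in the orbifold group gives a branched cover $\widehat\Sigma\to\Sigma$ to which $\psi$ lifts. The lifted foliations have no one-pronged singularities, so the lift is pseudo-Anosov on the closed surface $\widehat\Sigma$. Its mapping torus is hyperbolic by Thurston's theorem, and it maps to $N$ as required. ∎

## 5. Topological construction of fiber-preserving domination

In this section, $N$ is closed and hyperbolic, with fibration $\pi_N$.

### 5.1. Construction of the inner core $Z$

**Proposition 5.1.** *There are surfaces $A$ and $F$ with connected boundary, and two copies $A_+,A_-\subset\operatorname{int}F$ of $A$, with the following properties. Let*
$$Z=(F\times[0,1])\cup(A\times[1,2]),$$
*where $A\times\{1\}$ is glued to $A_+\times\{1\}$ and $A\times\{2\}$ to $A_-\times\{0\}$. Then $Z$ is realized and has connected boundary. Moreover, there are a section $\sigma:S^1\to N$ of $\pi_N$ and a map $f_0:Z\to N$ such that:*

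1. *$\pi_N\circ f_0$ represents the class $\theta\in H^1(Z;\mathbb Z)$ dual to $A\times\{3/2\}$;*
2. *$f_0(\partial Z)\subset\sigma(S^1)$;*
3. *$f_0$ is a homeomorphism over some open ball in $N\setminus\sigma(S^1)$.*

*Proof.* Choose the monodromy to be the identity near a disc in the fiber, and let $A$ be the complement of that disc. Then $N$ is the union of a solid torus around a section $\sigma$ and the mapping torus $N_0=(A\times[0,2])/\!\sim$.

Take disjoint proper arcs $a_1,\dots,a_k$ in $A\times\{1/2\}$ that cut it into a disc. Their exterior in $N_0$ is a copy of $A\times I$ with a 1-handle attached, so it is a handlebody. Thus $N_0$ is a handlebody with 2-handles $D^2\times a_i$ attached. This handle structure makes $N_0$ a regular neighborhood of a 2-complex $L$, consisting of a graph and one 2-cell for each $a_i$.

After an isotopy, $L$ is a subcomplex of an iterated barycentric subdivision of a geometric triangulation of $N$. This subdivision can be taken to be geometric. Apply Theorem 2.1 to it, and let $Z\subset\mathcal Z$ be the union of the pieces corresponding to simplices of $L$.

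The group $\pi_1(\mathcal Z)$ is obtained from $\pi_1(N^{(1)})$ by amalgamating the groups $\pi_1(S_\Delta)$ along their boundary subgroups. The group $\pi_1(Z)$ is obtained in the same way from the free factor $\pi_1(L^{(1)})$, using only the triangles of $L$. Reduced words remain reduced, so $Z$ is $\pi_1$-injective in $\mathcal Z$. It is irreducible, being a union of handlebodies along incompressible annuli. Hence $Z$ is realized.

Each triangle of $L$ lies in one of the $k$ two-cells. So $Z$ is obtained from $N_0$ by replacing each $D^2\times a_i$ by $\Sigma_i\times a_i$, where $\Sigma_i$ has connected boundary. In particular, $\partial Z$ is connected. Pinching each $\Sigma_i$ to $D^2$ gives a map $(Z,\partial Z)\to(N_0,\partial N_0)$. We follow it by the fiber-preserving map $N\to N$ that shrinks the solid torus onto $\sigma(S^1)$. The composition $f_0$ satisfies (1)–(3).

It remains to describe the modified slab $A\times[0,1]$. Slide one end of $a_i$ up the side of the slab and across the top, until it lies above the midpoint of $a_i$. Slide the other end down the side and across the bottom in the same way. This ambient isotopy makes all the arcs vertical. It pushes the top and the bottom into themselves, onto subsurfaces $A_+\times\{1\}$ and $A_-\times\{0\}$ that miss the ends of the arcs. Modifying the slab along the vertical arcs gives $F\times[0,1]$, where $F$ is $A$ with $k$ discs replaced by the $\Sigma_i$. ∎

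### 5.2. Construction of the outer core $Y$

We first add two 1-handles to $Z$, and represent $\theta$ by a surface whose boundary runs over them in a sufficiently complicated way.

**Construction 5.2.** Let $F_1$ be the boundary connected sum of $F$ and a one-holed torus. Fix a non-zero homomorphism
$$\lambda:H_1(F_1,F;\mathbb Z/2)\to\mathbb Z/2.$$
For each sign, attach disjoint bands to $A_\pm$ inside $\operatorname{int}F_1$, to obtain a surface $F_\pm$ whose complement is a collar of $\partial F_1$. We call these the *positive* and the *negative* bands. There are equally many of each kind. We require the following.

- (a) Along $\partial A_\pm$, the feet of the bands occur in the order $1,2,1,2,3,4,3,4,\dots$.
- (b) The value of $\lambda$ on the core of every band is $1$.
- (c) When $A_+$ and $A_-$ are identified with $A$, the $i$-th negative foot immediately follows the $i$-th positive foot on $\partial A$.

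To arrange this, start with bands satisfying (a). Their cores form a basis of $H_1(F_1,A_\pm;\mathbb Z/2)$. Homeomorphisms supported outside $A_\pm$ act on this space through the full symplectic group, which is transitive on non-zero functionals. Applying one of them gives (b). Sliding the feet gives (c).

Let $S_0=F_+\cup_AF_-$ be the abstract surface obtained from $A$ by attaching all the bands. Their feet occur in consecutive blocks of the form $abcdabcd$, so $\partial S_0$ is connected. Define
$$Y_0=(F_1\times[0,1])\cup(S_0\times[1,2]),$$
by identifying the two copies of $F_+\times\{1\}$ and gluing $F_-\times\{2\}$ to $F_-\times\{0\}$. Then $Z\subset Y_0$.

Let $c=\partial S_0\times\{3/2\}$, and let $P$ be the closure of $\partial Y_0\setminus(\partial S_0\times[1,2])$. The surface $P$ consists of an annulus running from $\partial F_+\times\{1\}$ to $\partial F_-\times\{0\}$, with the negative bands attached to the first circle and the positive bands attached to the second.

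Each thickened band in $S_0\times[1,2]$ is a ball that meets the rest of $Y_0$ in a disc. Hence $Y_0$ collapses onto $(F_1\times[0,1])\cup(A\times[1,2])$ and is homeomorphic to it. This is the boundary connected sum of $Z$ and two solid tori.

It follows that $Y_0$ is realized. Indeed, choose a small disc in $\Omega(\pi_1Z)$ and a loxodromic element of $\Gamma$ with both fixed points inside it. Theorem 2.3, with $C$ trivial, applies to $\pi_1(Z)$ and a high power of this element. We do this twice.

**Lemma 5.3.**

1. *The curve $c$ is nontrivial and is not a proper power in $\pi_1(Y_0)$.*
2. *The surface $P$ is $\pi_1$-injective in $Y_0$, and no essential loop in $P$ is homotopic in $Y_0$ into $Z$.*

*Proof.* By the collapse above, $\pi_1(Y_0)$ is an HNN extension of $\pi_1(F_1)$ over $\pi_1(A)$. A loop that crosses $A\times\{3/2\}$ is cut into arcs, which we view as paths in $F_1$ with ends in $A_\pm$. Call the loop *reduced* if no arc returning to the side where it started is homotopic, rel endpoints, into the corresponding subsurface $A_\pm$.

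By the normal form theorem, a reduced loop cannot be homotoped off $A\times\{3/2\}$. Also, its free homotopy class determines its cyclic sequence of arcs, up to homotopies keeping the ends in $A_\pm$. Any loop in $Z$ can be homotoped within $Z$ to be reduced or to miss $A\times\{3/2\}$. Therefore $\lambda$ vanishes on every arc of a reduced loop that is homotopic into $Z$.

(1) By (c), the curve $c$ runs alternately over positive and negative bands. It traverses each band once in each direction. So it is reduced, and its arcs are pairwise distinct. The sequence of arcs of a proper power would be periodic.

(2) Let $\gamma$ be an essential loop in $P$. If it is homotopic into the annulus, it is a non-zero power of $\partial F_1$. Such an element is not conjugate in $\pi_1(F_1)$ into $\pi_1(F)$, and in particular not into $\pi_1(A_\pm)$. Hence it is nontrivial in $\pi_1(Y_0)$ and is not conjugate into $\pi_1(Z)$.

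Otherwise, $\gamma$ is a cyclic concatenation, without backtracking, of band cores and paths in the annulus. After the collapse, these are exactly the arcs of $\gamma$. By (b), a band core is not homotopic into $A_\pm$.

Consider a path in the annulus with both ends on $\partial F_+$. It is homotopic to a nonconstant immersed path in $\partial F_+$ between negative feet. By (c), it runs over at least one positive band. The boundary of $F_+$ spells a cyclically reduced word in the positive bands and the standard generators of $\pi_1(A_+)$. So the path is not homotopic into $A_+$. The same holds with the signs exchanged.

Thus $\gamma$ is reduced and has an arc on which $\lambda=1$. ∎

The next theorem is proved in Section 6.

**Theorem 5.4.** *Let $X$ be realized, with non-cyclic fundamental group. Let $U\subset\partial X$ be an annulus whose core is nontrivial and is not a proper power in $\pi_1(X)$. Then there is a surface $R$, with $\chi(R)<0$ and one or two boundary components, such that the following manifold is realized: take $R\times I$, and to each component of $\part R\times I$ glue a copy of $X$ along $U$.*

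Apply it to $X=Y_0$ and $U=\partial S_0\times[1,2]$, and call the result $Y$. We regard $Z$ as lying in the first copy of $Y_0$, and put $H=\pi_1(Z)<\pi_1(Y)$. Let $S$ be the closed surface obtained by capping off $R$ with the copies of $S_0$.

**Lemma 5.5.**

1. *The manifold $Y$ is the exterior of a connected graph lying in a fiber of a fibered closed 3-manifold $W$. The surface $S\subset Y$ is another fiber, and the class of the fibration restricts to $\theta$ on $Z$.*
2. *No nontrivial element of $H$ is conjugate in $\pi_1(Y)$ into the image of $\pi_1(\partial Y)$.*

*Proof.* (1) The manifold $Y$ consists of $S\times[1,2]$ and one or two copies of $F_1\times[0,1]$ joining its two ends. These copies define a homeomorphism between two subsurfaces of $S$. It preserves orientation, because $Y$ is orientable. Since $\partial F_1$ is connected, the complements of the two subsurfaces are connected. They have the same Euler characteristic and the same number of boundary components.

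So the homeomorphism extends over $S$. The mapping torus $W$ of the extension is $Y\cup(Q\times[0,1])$, where $Q$ is one of these complements. Take the graph to be a spine of $Q\times\{1/2\}$. The last assertion holds because $S\cap Z=A\times\{3/2\}$.

(2) Suppose that a loop $\gamma\subset\partial Y$ is conjugate to $h\in H\setminus\{1\}$. The annuli $\partial R\times I$ split $\pi_1(Y)$ as a graph of groups, and $\gamma$ is elliptic for this splitting. Homotope $\gamma$ in $\partial Y$ to meet the annuli minimally.

If $\gamma$ still meets them, one of its arcs can be homotoped into an annulus within its own piece. For an arc in $R\times\partial I$, this contradicts minimality. By Lemma 5.3(2), the same is true for an arc in $P$ with both ends on one component of $\partial P$. If the arc joins the two components of $\partial P$, then Lemma 5.3(2) makes them freely homotopic in $P$. This is impossible, since $P$ is not an annulus.

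Hence $\gamma$ lies in a single piece. Then $h$ is conjugate within $\pi_1(Y_0)$ to a loop in $P$ or to a power of $c$. As $c$ is parallel to $\partial P$, both cases contradict Lemma 5.3(2). ∎

### 5.3. Construction of the fibration

**Proposition 5.6.** *There are finite covers $M'\to M_1\to M$, with $Y$ embedded in $M_1$, and a fibration of $M'$ whose class agrees with $\theta$ on $H\cap\pi_1(M')$.*

*Proof.* **Step I. A norm-minimizing surface.** By Theorem 3.1, $\pi_1(Y)$ is a virtual retract of $\pi_1(M)$, and hence is separable. So there is a finite cover $M_1$ containing $Y$ as a submanifold, with a retraction $r:\pi_1(M_1)\to\pi_1(Y)$. As $Y$ is aspherical, $r$ is induced by a map $M_1\to Y$.

Let $\phi\in H^1(M_1;\mathbb Z)$ be dual to $S$, so that $\phi|_H=\theta$. The composition $M_1\to Y\subset W$ takes $[S]$ to the class of a fiber. By (T1) and (T2),
$$x(\phi)=-\chi(S).\tag{5.1}$$

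The class $\phi$ is not fibered. Otherwise $S$ would be a fiber of $M_1$, and $\pi_1(Y)$ would be all of $\pi_1(M_1)$. By Stallings' fibration theorem, $\phi$ is not fibered in any finite cover either. We use the same symbols for classes and their pullbacks.

By (T3), there is a finite cover $M_2\to M_1$ in which $\phi$ lies in the closure of a fibered cone. Let $\eta$ be an integral class in that open cone.

**Step II. A correction supported over $Y$.** By Lemmas 5.5(2) and 3.2, there are a finite-index subgroup $G_1<\pi_1(Y)$ and a homomorphism $\rho:G_1\to H$. It is the identity on $G_1\cap H$, and it kills every element of $G_1$ that is conjugate into $\pi_1(\partial Y)$. Put
$$G_3=\{g\in G_1\cap\pi_1(M_2):\rho(g)\in\pi_1(M_2)\}.$$
This subgroup has finite index in $\pi_1(Y)$. Let $M_3$ be the cover corresponding to $\pi_1(M_2)\cap r^{-1}(G_3)$. One component $Y_3$ of the preimage of $Y$ has fundamental group $G_3$.

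The class $\eta\circ\rho\in H^1(Y_3;\mathbb Z)$ vanishes on every component of $\partial Y_3$. It is therefore represented by a smooth map $a:Y_3\to\mathbb R/\mathbb Z$ that equals $0$ near the boundary. Extend $a$ by $0$ over $M_3$, and let $\alpha\in H^1(M_3;\mathbb Z)$ be its class. Then
$$\alpha=\eta\quad\text{on }H_3:=H\cap\pi_1(M_3)=H\cap G_3.\tag{5.2}$$

**Step III. The norm is affine in the direction of $\alpha$.** We claim that in $M_3$, for all large integers $n$,
$$x(n\phi+\alpha)+x(n\phi-\alpha)\le 2n\,x(\phi).\tag{5.3}$$
This reflects the relation between guts and cones of the Thurston norm studied by Agol and Zhang [AZ]. We give a direct proof.

Let $t:W\to\mathbb R/\mathbb Z$ be the fibration, normalized so that the graph of Lemma 5.5 lies in $t^{-1}(0)$ and $S=t^{-1}(1/2)$. Identify $\operatorname{int}Y$ with the complement of the graph in $W$, keeping $S$ fixed. Then $t$ is a submersion on $\operatorname{int}Y$ that tends to $0$ at $\partial Y$. Extending it by $0$ gives a continuous map $M_1\to\mathbb R/\mathbb Z$ that represents $\phi$.

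Pull this map back to $M_3$. Let $O$ and $S_3$ be the full preimages of $\operatorname{int}Y$ and $S$; they may be disconnected. Choose a vector field $v$ on $O$ with $dt(v)=1$.

The support of $a$ is a compact subset of $O$. For $n>\max|da(v)|$, the maps $t_\pm=nt\pm a$ have positive derivative along $v$ on $O$, and they vanish outside $O$. So $T_\pm=t_\pm^{-1}(1/2)$ are closed, possibly disconnected surfaces in $O$. They are positively transverse to $v$ and dual to $n\phi\pm\alpha$. The maps $t_\pm$ and $t$ define classes in $H^1(M_3,M_3\setminus O)\cong H_2(O)$. Since $t_++t_-=2nt$, we get
$$[T_+]+[T_-]=2n[S_3]\quad\text{in }H_2(O).$$

For any closed surface in $O$ positively transverse to $v$, the Euler class of $\ker dt$ evaluates to its Euler characteristic. Hence
$$\chi(T_+)+\chi(T_-)=2n\chi(S_3).$$
The components of $O$ are aspherical, so this Euler class vanishes on spheres. Thus $T_\pm$ has no sphere components, and $x(n\phi\pm\alpha)\le-\chi(T_\pm)$. Finally, $x(\phi)=-\chi(S_3)$ in $M_3$, by (5.1) and (T1). This proves (5.3).

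**Step IV. The fibered class.** Let $\mathcal C$ be the fibered cone of $M_3$ containing $\eta$. The classes $s\phi+\eta$, for $s\ge0$, form a ray in $\mathcal C$, so $\phi\in\overline{\mathcal C}$. Write $\overline{\mathcal C}=\{x=e\}$ with $e\le x$ linear. Then
$$e(n\phi+\alpha)+e(n\phi-\alpha)=2n\,x(\phi).$$
By (5.3), $x=e$ at both $n\phi+\alpha$ and $n\phi-\alpha$. In particular $n\phi-\alpha\in\overline{\mathcal C}$, and so $(n\phi-\alpha)+\eta\in\mathcal C$.

Put $\beta=\eta-\alpha$. We have shown that $\xi=\phi+\beta/n$ is a rational fibered class for all large $n$. By (5.2), it agrees with $\theta$ on $H_3$.

It remains to make $\xi$ integral and primitive. We have $\beta\ne0$, since $\phi$ is not fibered. Also, $\beta$ vanishes on $H_3$ while $\phi$ does not. So the two classes are independent, and there is $g\in\pi_1(M_3)$ with $\phi(g)=0$ and $\beta(g)>0$. Take $n$ to be a large multiple of $\beta(g)$. Then $\xi$ has value $1$ on a power of $g$.

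Let $M'$ be the finite cover corresponding to $\xi^{-1}(\mathbb Z)$. Its group contains $H_3$, and $\xi$ is a primitive integral fibered class on it. ∎

### 5.4. Construction of the map

*Proof of Theorem 1.2.* By Section 4, we may assume that $N$ is hyperbolic and that the conclusion of Theorem 3.1 holds. Let $\pi':M'\to S^1$ be the fibration given by Proposition 5.6. Let $Z'\subset M'$ be the component of the preimage of $Z$ with group $H\cap\pi_1(M')$. Let $f':Z'\to N$ be the covering map to $Z$ followed by $f_0$.

The maps $\pi_N\circ f'$ and $\pi'|_{Z'}$ both represent $\theta$, so they are homotopic. By homotopy extension, there is $u:M'\to S^1$, homotopic to $\pi'$, with $u|_{Z'}=\pi_N\circ f'$. Define
$$f=f'\ \text{ on }Z',\qquad f=\sigma\circ u\ \text{ on }M'\setminus\operatorname{int}Z'.$$
These agree on $\partial Z'$ by Proposition 5.1(2). By Proposition 5.1(3), $|\deg f|$ equals the degree of $Z'\to Z$, so it is non-zero.

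We have $\pi_N\circ f=u\simeq\pi'$. Lifting this homotopy through the bundle $\pi_N$ deforms $f$ to a fiber-preserving map. ∎

*Proof of Corollary 1.3.* For (1), apply Theorem 1.2 to the mapping torus of $\psi$, and let $p$ be the restriction of $f$ to a fiber. Then $\deg p=\pm\deg f$, and $p\psi'\simeq\psi p$.

For (2), the eigenvalues of a homological monodromy are algebraic units, since it is an invertible integer matrix. Conversely, let $B\in\mathrm{GL}_d(\mathbb Z)$ be the companion matrix of a given unit. The symplectic matrix $B\oplus(B^T)^{-1}$ is induced by a homeomorphism $\psi$ of the closed surface of genus $d$. The map $p$ from (1) is surjective on rational homology, so every eigenvalue of $\psi_*$ is an eigenvalue of $\psi'_*$. ∎

## 6. Proof of the attaching theorem

We now prove Theorem 5.4. The main task is to find a closed surface subgroup that contains a given element and has its limit set in a given disc. We combine many surface groups with small limit circles, and then take a boundary component of the resulting manifold. Producing surfaces as boundaries of combined manifolds is an idea used in [BC, CF].

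### 6.1. Combination with control of the limit set

The following is Gitik's ping-pong argument [Gi], with the position of the limit set recorded.

**Lemma 6.1.** *Let $C_0<\Gamma$ be trivial or generated by a loxodromic element, and let $E\subset S^2$ be closed and $C_0$-invariant. Let $K_1,K_2<\Gamma$ be convex cocompact groups containing $C_0$, with $\Lambda(K_i)\cap E\subset\Lambda(C_0)$.*

*Then there is a convex cocompact $J<\Gamma$ that contains $C_0$ and finite-index subgroups of both $K_i$, and satisfies $\Lambda(J)\cap E\subset\Lambda(C_0)$.*

*Proof.* Fix $o\in\mathbb H^3$. The group $C=K_1\cap K_2$ is convex cocompact, hence separable. Given $\ell>0$, choose finite-index subgroups $K_i'<K_i$ containing $C$, such that $d(go,o)\ge\ell$ for all $g\in K_i'\setminus C$. Then also
$$d(go,Co)\ge\ell\qquad(g\in K_i'\setminus C).\tag{6.1}$$
We show that $J=\langle K_1',K_2'\rangle$ works for large $\ell$.

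Each $g\in J\setminus C$ is a product $g_1\cdots g_m$ with factors alternately in $K_1'\setminus C$ and $K_2'\setminus C$. By moving elements of $C$ to the right, we may assume that for $j<m$, the element $g_j$ moves $o$ least among the elements of $g_jC$. Then $d(y,Co)=d(y,o)$ for all $y\in[o,g_j^{-1}o]$.

If such a point $y$ is within distance $1$ of $[o,g_{j+1}o]$, it is at bounded distance from both $K_1o$ and $K_2o$. By discreteness, it is at bounded distance from $Co$, and hence from $o$. These bounds do not depend on $\ell$.

Thus the broken geodesic through $o,g_1o,g_1g_2o,\dots,go$ has segments of length at least $\ell$, and uniformly bounded backtracking at its corners. For large $\ell$, the local-to-global principle puts it within Hausdorff distance $D$ of $[o,go]$, where $D$ is independent of $\ell$. Each $K_i'o$ is quasiconvex, so $Jo$ is quasiconvex, and $J$ is convex cocompact.

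Suppose that $\zeta\in(\Lambda(J)\cap E)\setminus\Lambda(C_0)$. Then $\zeta\notin\Lambda(K_1)\cup\Lambda(K_2)$. Take a sequence of points $go$ converging to $\zeta$, with $g\in J\setminus C$. The corresponding points $g_1o$ stay bounded, since otherwise they would accumulate at $\zeta$. Therefore the ray $[o,\zeta)$ passes within $D$ of a point $ho$, with $h\in(K_1'\cup K_2')\setminus C$.

By (6.1), it now suffices to prove the following statement, which does not involve $\ell$: the points of $K_1o\cup K_2o$ lying within $D$ of rays from $o$ to $E$ stay at bounded distance from $C_0o$.

Suppose not, and take such points $y_n$ with $d(y_n,C_0o)\to\infty$. Translate them by $C_0$ so that $o$ is a closest point of $C_0o$ to each $y_n$. A subsequence converges to a point $\zeta'\in\Lambda(K_i)\setminus\Lambda(C_0)$. Each $y_n$ is within $D$ of a ray from a point of $C_0o$ to a point of $E$. The initial points of these rays stay away from $\zeta'$, so their endpoints converge to $\zeta'$. Hence $\zeta'\in E$, contrary to the hypothesis. ∎

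### 6.2. Closed surfaces with prescribed limit set

**Proposition 6.2.** *Let $c\in\Gamma$ be loxodromic, and let $B\subset S^2$ be a $c$-invariant closed disc with both fixed points of $c$ on its boundary. Put $E=S^2\setminus\operatorname{int}B$ and $E^*=E\setminus\mathrm{Fix}(c)$.*

*Then $c$ lies in a convex cocompact closed surface subgroup $K<\Gamma$ such that $E^*\subset\Omega(K)$ and $gE\cap E=\emptyset$ for all $g\in K\setminus\langle c\rangle$.*

*Proof.* The sets $B\setminus\mathrm{Fix}(c)$ and $E^*$ are strips on which $\langle c\rangle$ acts with compact annular quotients. Divide a fundamental arc of the core line of the first strip into two subarcs. Enclose them in closed discs $D_1,D_2\subset\operatorname{int}B$, each disjoint from its own translates by non-zero powers of $c$.

Along the arc, choose small round circles $C_1,\dots,C_m$, each contained in $\operatorname{int}D_1$ or $\operatorname{int}D_2$. We require that $C_j$ crosses $C_{j+1}$, and that $C_m$ crosses $cC_1$. Apply Theorem 2.2 to thin annuli around these circles. We obtain closed surface groups $L_1,\dots,L_m$, each with limit set in $\operatorname{int}D_1$ or $\operatorname{int}D_2$. Crossing circles give intersecting limit sets, so
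$$\Lambda_0=\bigcup_{n\in\mathbb Z}\bigcup_{j=1}^m c^n\Lambda(L_j)$$
is connected.

Fix $i\in\{1,2\}$. Combine the groups $L_j$ belonging to $D_i$ by repeated use of Lemma 6.1, with trivial $C_0$ and the closed set $S^2\setminus\operatorname{int}D_i$. We get a convex cocompact group $P_i$ that contains finite-index subgroups of these $L_j$ and has limit set in $\operatorname{int}D_i$. By residual finiteness and proper discontinuity, we may replace $P_i$ by a finite-index subgroup whose nontrivial elements move $S^2\setminus\operatorname{int}D_i$ off itself.

By Theorem 2.3, each $\langle c,P_i\rangle$ is convex cocompact and has $E^*$ in its domain of discontinuity. Combine these two groups by Lemma 6.1, with $C_0=\langle c\rangle$ and the set $E$. We obtain a convex cocompact group $J$ with $E^*\subset\Omega(J)$. It contains $c$ and a finite-index subgroup of every $L_j$.

Let $J_1<J$ be generated by $c$ and the groups $J\cap L_j$. It is finitely generated, so it is convex cocompact. We have $\Lambda_0\subset\Lambda(J_1)$, and $g\Lambda_0$ meets $\Lambda_0$ for each of these generators $g$. Therefore $J_1\Lambda_0$ is connected. Its closure is $\Lambda(J_1)$, so the components of $\Omega(J_1)$ are simply connected.

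Let $K_0<J_1$ be the stabilizer of the component containing $E^*$. It contains $c$. It is the fundamental group of a boundary component of the Kleinian manifold of $J_1$. Hence it is a convex cocompact closed surface group, and $E^*\subset\Omega(K_0)$.

By proper discontinuity, the elements $g\in K_0$ with $gE^*\cap E^*\ne\emptyset$ lie in finitely many double cosets $\langle c\rangle g\langle c\rangle$. Any other element with $gE\cap E\neq\emptyset$ sends a fixed point of $c$ to a fixed point of $c$. It therefore lies in the maximal cyclic subgroup containing $c$, which adds finitely many cosets. By separability of $\langle c\rangle$, some finite-index subgroup $K<K_0$ contains $c$ and misses all these double cosets other than $\langle c\rangle$. ∎

*Proof of Theorem 5.4.* Let $c\in\pi_1(X)$ represent the core of $U$. Let $B$ be the closure in $S^2$ of the $c$-invariant lift of $U$ to $\Omega(\pi_1X)$. It is a closed disc with the two fixed points of $c$ on its boundary. Since $U$ is embedded and $\langle c\rangle$ is maximal cyclic in $\pi_1(X)$, we have $gB\cap B=\emptyset$ for all $g\in\pi_1(X)\setminus\langle c\rangle$.

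Take $K$ from Proposition 6.2. Its Kleinian manifold is $S'\times I$ for a closed surface $S'$. The quotient $E^*/\langle c\rangle$ is an essential annulus $U'\times\{1\}$ in its boundary. By Theorem 2.3,
$$X'=X\cup_{U=U'\times\{1\}}(S'\times I)$$
is realized.

If $U'$ separates $S'$, let $R$ be the union of $U'$ and one complementary component. Consider the submanifold $X\cup(R\times I)$ of $X'$.

If $U'$ does not separate, take the double cover of $S'$ dual to $U'$. It extends to a double cover of $X'$ containing two copies of $X$. The two lifts of $U'$ together separate the covering surface. Let $R$ be the union of these two annuli and one complementary component. Consider the union of $R\times I$ and the two copies of $X$.

In either case the submanifold is irreducible and is cut off by incompressible annuli, so it is realized. Each copy of $X$ is attached along a boundary collar of $R\times\{1\}$. These collars are isotopic in $\partial(R\times I)$ to $\partial R\times I$, so the submanifold has the required form. ∎
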